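\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bT}{\mathbf T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\size}{size}

\title[Jump inequalities for double recurrence]{An endpoint jump inequality\\ for Bourgain's double recurrence theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the jump quasi-seminorm of order $\varrho=2$ of the ergodic averages $N^{-1}\sum_{n\le N}f(T^{an}x)\,g(T^{bn}x)$ satisfies an $L^4\times L^4\to L^2$ estimate.

It follows that their $\varrho$-variation satisfies the same estimate for every $\varrho>2$. Do, Oberlin and Palsson had obtained variational bounds for sufficiently large $\varrho$. The order $2$ is best possible.
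\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the pointwise fluctuation of the bilinear ergodic averages
\[
\mathcal A_N(f,g)(x)=\frac1N\sum_{n=1}^N f(T^{an}x)\,g(T^{bn}x),\qquad N\ge1 .
\]
Here $T$ is an invertible measure-preserving transformation of a $\sigma$-finite measure space $(X,\mu)$, and $a,b$ are distinct nonzero integers.

Let $z=(z_t)$ be a family of complex numbers indexed by a subset of $\R$. Its $\varrho$-variation is
\[
\|z\|_{v(\varrho)}=\sup_{t_0<\dots<t_K}\Big(\sum_{i=1}^K|z_{t_i}-z_{t_{i-1}}|^\varrho\Big)^{1/\varrho}.
\]
For $\lambda>0$, the counting function $N_\lambda(z)$ is the supremum of those $K$ for which there are indices $s_1<t_1\le s_2<t_2\le\dots\le s_K<t_K$ with $|z_{t_i}-z_{s_i}|>\lambda$ for all $i$. When the $z_t$ are functions, we apply these definitions at each point, and the jump quasi-seminorm of order $2$ is
\[
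J^q(z)=\sup_{\lambda>0}\big\|\lambda\,N_\lambda(z)^{1/2}\big\|_{q}.
\]

Bourgain \cite{Bo90} proved that $\mathcal A_N(f,g)$ converges almost everywhere when $f$ and $g$ are bounded and $\mu$ is finite. Lacey \cite{Lac} proved the corresponding maximal inequalities; see also \cite{DTT,Dem}, and \cite{FK} for recent weighted versions. The first variational bounds are due to Do, Oberlin and Palsson \cite{DOP2}. For $a=-b=1$ they estimated the $\varrho$-variation in a wide range of $L^p$ spaces, provided $\varrho$ is sufficiently large. To our knowledge this is the strongest previous result on the pointwise variation of $\mathcal A_N$.

For Birkhoff's averages, on the other hand, the variation is bounded for all $\varrho>2$, and a jump inequality holds at $\varrho=2$ \cite{JKRW}. Several neighbouring results suggest the same threshold for $\mathcal A_N$. The range $\varrho>2$ was reached in a Walsh model \cite{DOP1}. It was also reached, along lacunary sequences, when the iterates are $n$ and a polynomial of degree at least two \cite{KMT}. The exponent $2$ is known for the \emph{norm} variation, where the times may not depend on $x$; this is an $L^4\times L^4\to L^2$ estimate of Durcik, Kova\v c, \v Skreb and Thiele \cite{DKST}, see also \cite{DDRST}.

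We prove the pointwise endpoint estimate.

\begin{theorem}\label{thm}
For all $f,g\in L^4(\mu)$ one has
\[
J^2\big(\mathcal A_N(f,g):N\ge1\big)\le C\,\|f\|_4\,\|g\|_4,
\]
where $C$ depends only on $a$ and $b$.
\end{theorem}

\begin{corollary}\label{cor}
For every $\varrho>2$ and all $f,g\in L^4(\mu)$,
\[
\big\|\,\|\mathcal A_N(f,g)\|_{v(\varrho)}\big\|_2\le C\,\frac{\varrho}{\varrho-2}\,\|f\|_4\,\|g\|_4 .
\]
\end{corollary}

The corollary is false for $\varrho=2$, and the theorem is false if the power $1/2$ of $N_\lambda$ is increased; see Section~\ref{s:var}. Both statements contain Bourgain's theorem, which is not used in the proof.

The plan of the proof resembles that of Casarino, Ciatti and Sj\"ogren \cite{CCS}, who obtained an endpoint jump inequality for nonsymmetric Ornstein--Uhlenbeck semigroups (see also \cite{CCS2}). They cut the space into patches. On each patch they replace the kernel by a frozen one whose jumps are known, they estimate the difference in a variation seminorm, and then they add the counting functions. We work in the phase plane. Our patches are the trees of Lacey and Thiele \cite{LT}. When the frequency of a tree is frozen, what remains is a martingale, up to errors of finite $2$-variation.

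The new difficulty is that the patches do not have bounded overlap. About $n$ trees of amplitude $1/n$ lie over a typical point, for every dyadic $n$, and adding their contributions leads to a divergent series. In \cite{Lac,DTT,DOP2} a gain in $n$ comes from multi-frequency lemmas in the style of Bourgain \cite{Bo89}, combined with the Rademacher--Menshov argument. We obtain a gain at $\varrho=2$ in Section~\ref{s:forest}. We stop whenever one of the frozen martingales moves by a small fraction of $\lambda$, and collect the stopping times in packs whose length is a power of $n$. Few jumps pass from one pack to another, and within a pack the Rademacher--Menshov argument loses only $\log n$, however small $\lambda$ is.

Our result concerns the single pair of exponents $(4,4)$, which enters through Lemma~\ref{l:energy}. We do not settle the jump inequality in the whole range of exponents of \cite{Lac,DOP2}.

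Section~\ref{s:sub} lists some properties of the counting function, and Section~\ref{s:line} transfers the problem to the real line. In Section~\ref{s:dec} the averages are written as a main operator plus a difference, and the difference is estimated in Section~\ref{s:diff}. The main operator is localized in Section~\ref{s:loc} and treated in Sections~\ref{s:forest} and~\ref{s:main}. The corollary and the counterexamples are in Section~\ref{s:var}.

\subsection*{Notation}
Implicit constants may depend on $a$, $b$ and on a Lebesgue exponent. We put $e(t)=e^{2\pi it}$, $\hat f(\xi)=\int f(x)e(-x\xi)\,dx$ and $k_r(s)=r^{-1}k(s/r)$ for a kernel $k$. The Hardy--Littlewood maximal operator is $\mathcal M$. The center of an interval $K$ is $x_K$, and $CK$ is the concentric dilate. A dyadic grid is a nested sequence of partitions of $\R$ into intervals of length $2^k$, $k\in\Z$, and $\E_k$ is the conditional expectation for the $k$th partition.

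\section{Subadditivity and convexity}\label{s:sub}

The counting function does not increase under a monotone change of the index, and it is lower semicontinuous under pointwise convergence. Also
\begin{equation}\label{NV}
\lambda^2N_\lambda(z)\le\|z\|_{v(2)}^2\le4\sum_t|z_t|^2 .
\end{equation}
If $\sum\lambda_i\le\lambda$, a jump of $\sum z^i$ larger than $\lambda$ forces a jump of some $z^i$ larger than $\lambda_i$. Hence
\begin{equation}\label{sub}
N_\lambda\Big(\sum_iz^i\Big)\le\sum_iN_{\lambda_i}(z^i).
\end{equation}
With $\lambda_i=\lambda/(2i^2)$ this gives
\begin{equation}\label{subJ}
J^q\Big(\sum_{i\ge1}z^i\Big)\le2\sum_{i\ge1}i^2J^q(z^i),\qquad q\ge1 .
\end{equation}

The next lemma is a simple case of the convexity found in \cite{MSZ}.

\begin{lemma}\label{l:convex}
If $z$ is the average of families $z^\gamma$ with respect to a probability measure, then $J^2(z)\lesssim\sup_\gamma J^2(z^\gamma)$.
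\end{lemma}

\begin{proof}
We may assume that the index set is finite. Let $\Theta_\lambda(z)$ be the supremum of $\sum_i(|z_{t_i}-z_{s_i}|-\lambda)_+$ over all $s_1<t_1\le s_2<\cdots$. This is convex in $z$, and
\[
\lambda N_{2\lambda}(z)\le\Theta_\lambda(z)\le\sum_{d\ge0}2^{d+1}\lambda N_{2^d\lambda}(z).
\]
Thus $\lambda\int N_{2\lambda}(z)\le\sup_\gamma\int\Theta_\lambda(z^\gamma)\le4\lambda^{-1}\sup_\gamma J^2(z^\gamma)^2$.
\end{proof}

We use two known inequalities. The first is the jump inequality for martingales \cite{PX,Bo89}, see also \cite{JSW}:
\begin{equation}\label{mart}
J^q(\E_kh:k\in\Z)\lesssim\|h\|_q,\qquad1<q<\infty .
\end{equation}
The second is the Rademacher--Menshov inequality in the form used in \cite{LL}:
\begin{equation}\label{RM}
\|(Y_i)_{i=0}^{2^s}\|_{v(2)}\le\sqrt2\,\sum_{d=0}^s\Big(\sum_{0\le i<2^{s-d}}|Y_{(i+1)2^d}-Y_{i2^d}|^2\Big)^{1/2}.
\end{equation}
It holds because an interval of indices is a union of dyadic ones, at most two of each length.

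\section{Passage to the real line}\label{s:line}

For Schwartz functions $f,g$ on $\R$ we put
\[
F(x,s)=f(x+as)\,g(x+bs),\qquad A_t(x)=\frac1t\int_0^tF(x,s)\,ds .
\]

\begin{theorem}\label{thm:R}
One has $J^2(A_t:t>0)\lesssim\|f\|_4\|g\|_4$.
\end{theorem}

\begin{proof}[Deduction of Theorem \ref{thm}]
We follow \cite{Cal,DTT}. Replacing $T$ by a power, we may assume that $a$ and $b$ are coprime. Let $\epsilon=\epsilon(a,b)$ be small, and let $\chi\ge0$ be smooth, supported in $[-\epsilon,\epsilon]$ and equal to $1$ on $[-\epsilon/2,\epsilon/2]$. For finitely supported $f_0,g_0$ on $\Z$ define
\[
f(x)=\sum_kf_0(k)\chi(x-k+a/2),\qquad g(x)=\sum_kg_0(k)\chi(x-k+b/2).
\]
Let $m\in\Z$ and $|y|\le\epsilon/4$. If $F(m+y,s)\ne0$, then $a(s+\frac12)$ and $b(s+\frac12)$ are within $2\epsilon$ of integers. By B\'ezout's identity, $s+\frac12$ is then within $O(\epsilon)$ of an integer. Therefore
\[
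A_N(m+y)=\frac{c(y)}N\sum_{n=1}^Nf_0(m+an)\,g_0(m+bn),
\]
where $c(y)=\int\chi(y+ar)\chi(y+br)\,dr\gtrsim1$. So Theorem~\ref{thm:R} implies Theorem~\ref{thm} for the shift on $\Z$.

For a general system, restrict $N$ to $[1,N_0]$. Apply the result on $\Z$ to the sequences $f(T^mx)$ and $g(T^mx)$, cut off to $|m|\le K+(|a|+|b|)N_0$, and keep only $|m|\le K$ on the left. Integrate the squared inequality in $x$, use Cauchy--Schwarz, and divide by $2K+1$. Then let $K\to\infty$ and $N_0\to\infty$.
\end{proof}

From now on until the end of Section~\ref{s:main}, $f$ and $g$ are Schwartz functions with $\|f\|_4=\|g\|_4=1$.

\section{The decomposition}\label{s:dec}

Fix a power of two $L\ge4\max(|a|,|b|)$. Given $\delta\in[1,L)$ and $y,\theta\in\R$, a \emph{tile} is a rectangle $P=I_P\times\omega_P$ with
\[
I_P=y+\delta L^k[j,j+1),\qquad\omega_P=\theta+\delta^{-1}L^{-k}[j',j'+1),\qquad j,j',k\in\Z .
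\]
Let $x_P$ be the center of $I_P$. Divide $\omega_P$ into $L$ equal intervals, numbered from the left starting at $0$. Those with numbers $L/2+a$, $L/2+b$ and $L/2$ are called $\omega_P^1$, $\omega_P^2$ and $\omega_P^3$, and their centers are $\theta_P^i$. They are pairwise disjoint, and
\begin{equation}\label{nest}
\omega_P^i\subsetneq\omega_{P'}^i\quad\Longrightarrow\quad\omega_P\subset\omega_{P'}^i .
\end{equation}

Let $(\nu_1,\nu_2,\nu_3)=(b,-a,b-a)$. Choose a smooth $\rho\ge0$ supported in $(-\frac1{4L},\frac1{4L})$ with $\rho(0)>0$, and define $\phi_P^i$ by
\[
\widehat{\phi_P^i}(\xi)=\rho\big(|I_P|(\xi/\nu_i-\theta_P^i)\big)\,e(-x_P\xi).
\]
This Fourier transform is supported in $\nu_i\omega_P^i$, and $|I_P|\,|\phi_P^i(x)|$ decays faster than any power of $1+|x-x_P|/|I_P|$. For a set $\bP$ of tiles put
\[
c_P=\langle f,\phi_P^1\rangle\langle g,\phi_P^2\rangle,\qquad
S_r^{\bP}=\sum_{P\in\bP,\ |I_P|>r}c_P\,|I_P|\,\phi_P^3,\qquad r>0 .
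\]

\begin{proposition}\label{p:model}
For every finite set $\bP$ one has $J^2(S_r^{\bP}:r>0)\lesssim1$, uniformly in $\delta,y,\theta$.
\end{proposition}

This is proved in Sections~\ref{s:loc}--\ref{s:main}. We now average over the grids, as in \cite{LT2}, to produce the main operator.

Write $\zeta=a\xi+b\eta$. We say that an operator has symbol $\kappa(\zeta)$ if it is given by $\iint\hat f(\xi)\hat g(\eta)\kappa(\zeta)e(x(\xi+\eta))\,d\xi\,d\eta$. If $*$ denotes convolution in $s$, then $(k*F)(x,0)$ has symbol $\hat k(\zeta)$.

The sum of $c_P|I_P|\phi_P^3$ over all tiles with $|I_P|=t$ converges absolutely. Averaging it in $y$ and $\theta$ over full periods replaces $\sum_{I_P}|I_P|$ by $\int dx_P$ and $\sum_{\omega_P}$ by $t\int d\theta_P^3$. With $z=\zeta/(ab(a-b))$ we have
\[
\frac\xi{\nu_1}=\frac{\xi+\eta}{\nu_3}+az,\qquad\frac\eta{\nu_2}=\frac{\xi+\eta}{\nu_3}+bz .
\]
The average therefore has symbol $\Psi(t\zeta)$, where
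\[
\Psi(\zeta)=\int\rho\big(v+a(z-1/L)\big)\,\rho\big(v+b(z-1/L)\big)\,\rho(v)\,dv .
\]
This function is smooth, nonnegative, not identically zero, and supported where $\frac1{2L}\le z\le\frac3{2L}$. Define a Schwartz function $\varphi$ by
\[
\hat\varphi(\zeta)=c\int_{|\zeta|}^\infty\big(\Psi(t)+\Psi(-t)\big)\frac{dt}t,
\]
with $c$ chosen so that $\hat\varphi(0)=1$. The \emph{main operator} is $M_r(x)=(\varphi_r*F)(x,0)$.

\begin{lemma}\label{l:M}
Proposition \ref{p:model} implies that $J^2(M_r:r>0)\lesssim1$.
\end{lemma}

\begin{proof}
Let $r$ range over an interval $[r_0,r_1]\subset(0,\infty)$. By Fatou's lemma, the proposition extends to the set $\bP$ of all tiles with $r_0<|I_P|\le r_1$. Average $S_r^{\bP}$ in $y$ and $\theta$ over common periods, and then in $\delta$ with respect to $d\delta/(\delta\log L)$. By Lemma~\ref{l:convex}, the family with symbols $\int_r^{r_1}\Psi(t\zeta)\,dt/t$ satisfies $J^2\lesssim1$. Complex conjugation gives the same for $\Psi(-t\zeta)$. The sum of these two families is $(M_r-M_{r_1})/c$. It remains to let $r_0\to0$ and $r_1\to\infty$.
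\end{proof}

The difference between $A_t$ and the main operator is measured by
\[
\Delta_r=\sup_{r\le t\le2r}|A_t-M_r|+\|(A_t)_{r\le t\le2r}\|_{v(2)} .
\]

\begin{proposition}\label{p:diff}
One has $\int_0^\infty\|\Delta_r\|_2^2\,dr/r\lesssim1$.
\end{proposition}

The two propositions imply Theorem~\ref{thm:R}. Indeed, there is a sequence $r_k=2^kr_0$, $k\in\Z$, with $\sum_k\|\Delta_{r_k}\|_2^2\lesssim1$. Put $z_t=A_t-M_{r_k}$ for $r_k\le t<r_{k+1}$. Among nonoverlapping increments, at most two have exactly one endpoint in a given $[r_k,r_{k+1})$. Hence $\|z\|_{v(2)}^2\lesssim\sum_k\Delta_{r_k}^2$, and we conclude by \eqref{NV}, \eqref{sub} and Lemma~\ref{l:M}.

\section{The difference operator}\label{s:diff}

Let $\gamma(s)=e^{-\pi s^2}$, and define
\[
U(x,t,s)=(\gamma_t*F)(x,s),\qquad W=t\,\partial_sU .
\]
Then $\partial_tU=\frac t{2\pi}\partial_s^2U$. In this section $\|\cdot\|_2$ is taken in $x$, and we often omit that variable.

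\subsection{An energy estimate}
The proof of the following lemma is an instance of the telescoping method of \cite{Kov,DKST}.

\begin{lemma}\label{l:energy}
Uniformly in $\alpha>0$,
\[
\int_0^\infty\!\!\int\gamma_{\alpha t}(s)\big(\|W(t,s)\|_2^2+\|t\,\partial_sW(t,s)\|_2^2\big)\,ds\,\frac{dt}t\lesssim1 .
\]
\end{lemma}

\begin{proof}
Put $f_h(y)=f(y+h/2)\overline{f(y-h/2)}$ and
\[
\Phi(t,v)=\iint\gamma_t(h)\,|\widehat{f_h}(\zeta)|^2e^{-\pi v^2\zeta^2}d\zeta\,dh .
\]
By Plancherel's theorem,
\[
\Phi(t,v)=\iiint\gamma_t(h)\gamma_v(r)\,f(y+h+r)\overline{f(y+h)f(y+r)}f(y)\,dy\,dr\,dh .
\]
So $0\le\Phi\le1$ and $\Phi$ is symmetric. It is nonincreasing in $v$, hence also in $t$. Differentiating $\Phi(\beta t,\kappa t)$ in $t$ and discarding the contribution of the first variable, we get for all $\beta,\kappa>0$
\begin{equation}\label{diag}
\int_0^\infty\!\!\iint\gamma_{\beta t}(h)\,|\widehat{f_h}(\zeta)|^2\,\kappa^2t^2\zeta^2e^{-\pi\kappa^2t^2\zeta^2}d\zeta\,dh\,\frac{dt}t\le\frac1{2\pi}.
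\end{equation}
The same holds for $g$.

Now let $R(t,s)=\|U(t,s)\|_2^2$ and $\mathcal E(t)=\int\gamma_{\alpha t}(s)R(t,s)\,ds$. H\"older's inequality gives $0\le\mathcal E\le1$. Since $\partial_tR=\frac t{2\pi}(\partial_s^2R-2\|\partial_sU\|_2^2)$, we have
\begin{equation}\label{Eprime}
\frac1\pi\int\gamma_{\alpha t}\|W\|_2^2\,ds=-t\,\mathcal E'(t)+\frac{(1+\alpha^2)t^2}{2\pi}\int\gamma_{\alpha t}\,\partial_s^2R\,ds .
\end{equation}
Expand the square in $R$ and use $\gamma_t(r+h/2)\gamma_t(r-h/2)=\gamma_{t/\sqrt2}(r)\gamma_{\sqrt2t}(h)$. This gives
\[
R(t,s)=\iint\gamma_{\sqrt2t}(h)\,\widehat{f_{ah}}(\zeta)\,\widehat{g_{bh}}(-\zeta)\,e((a-b)s\zeta)\,e^{-\pi(a-b)^2t^2\zeta^2/2}\,d\zeta\,dh .
\]
With $\kappa^2=(a-b)^2(\alpha^2+\frac12)$, the modulus of the last term in \eqref{Eprime} is thus at most a constant times
\[
\iint\gamma_{\sqrt2t}(h)\,|\widehat{f_{ah}}(\zeta)|\,|\widehat{g_{bh}}(-\zeta)|\,\kappa^2t^2\zeta^2e^{-\pi\kappa^2t^2\zeta^2}d\zeta\,dh .
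\]
By Cauchy--Schwarz and \eqref{diag}, its integral with respect to $dt/t$ is $O(1)$. Integrating \eqref{Eprime}, we obtain the estimate for $W$.

Finally, $t\,\partial_sW(t,\cdot)=\sqrt2\,t\,(\gamma_{t/\sqrt2})'*W(t/\sqrt2,\cdot)$ and $t\,|(\gamma_{t/\sqrt2})'|\lesssim\gamma_t$. Because $\gamma_{\alpha t}*\gamma_t=\gamma_{t\sqrt{1+\alpha^2}}$, the estimate for $t\,\partial_sW$ follows from that for $W$ and Cauchy--Schwarz.
\end{proof}

\subsection{Proof of Proposition \ref{p:diff}}
We first compare $M_r$ with $U(r,0)$. There is a Schwartz function $k$ such that $\hat\varphi-\hat\gamma=2\pi i\zeta\,\hat k\,\widehat{\gamma_{1/\sqrt2}}$, since $\hat\varphi$ has compact support and $\hat\varphi(0)=1$. Thus
\[
M_r-U(r,0)=\sqrt2\,\big(k_r*W(r/\sqrt2,\cdot)\big)(0).
\]
As $|k|\lesssim\sum_{m\ge0}2^{-m}\gamma_{2^m}$, Cauchy--Schwarz and Lemma~\ref{l:energy} bound this difference in $L^2(dx\,dr/r)$.

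Next let $G_r(\tau)=\int_0^\tau(F(s)-U(r,0))\,ds$, so that $A_\tau=U(r,0)+G_r(\tau)/\tau$. Since $G_r(0)=0$,
\[
\Delta_r\lesssim|M_r-U(r,0)|+r^{-1}\|G_r\|_{v(2)},
\]
where the variation is over $0\le\tau\le2r$. The equation for $U$ gives
\[
G_r(\tau)=\int_0^\tau\big(U(r,s)-U(r,0)\big)ds-\frac1{2\pi}\int_0^r\big(W(t,\tau)-W(t,0)\big)dt .
\]
Define $p(t,r)\ge0$ by $p(t,r)^2=\int\gamma_r(s)(|W(t,s)|^2+|t\,\partial_sW(t,s)|^2)\,ds$. The first integral has total variation at most $2\int_0^{2r}|W(r,s)|\,ds\lesssim r\,p(r,r)$.

For a real $C^1$ function $w$ one has $|w(\tau')-w(\tau)|^2\le4\int_\tau^{\tau'}|ww'|$, as is seen by splitting the interval at a zero of $w$ if there is one; cf.\ \cite{JSW}. Applying this to real and imaginary parts, we find that $W(t,\cdot)$ has $2$-variation $\lesssim(r/t)^{1/2}p(t,r)$ on $[0,2r]$. Altogether
\[
r^{-1}\|G_r\|_{v(2)}\lesssim p(r,r)+\int_0^1u^{-1/2}\,p(ur,r)\,du .
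\]
By Lemma~\ref{l:energy}, the norm of $p(ur,r)$ in $L^2(dx\,dr/r)$ is bounded uniformly in $u$. Minkowski's inequality ends the proof. \qed

\section{Localization}\label{s:loc}

We begin the proof of Proposition~\ref{p:model}. After a dilation $\delta=1$, so each $|I_P|$ is a power of two. All sets of tiles will be finite. The arguments of this section are those of Lacey and Thiele \cite{LT,LT2}; we include them in the localized form that we need.

A \emph{tree} is a set $\bT$ of tiles together with an interval $I_\bT$ of the spatial grid and a number $\theta_\bT$, such that $I_P\subset I_\bT$ and $\theta_\bT\in\omega_P$ for all $P\in\bT$. A tile of $\bT$ is determined by $I_P$. For $h\in L^2$ and $i=1,2,3$ put
\[
\size_i(h,\bQ)^2=\sup_{K,\theta}\ \frac1{|K|}\sum_{\substack{P\in\bQ,\ I_P\subset K\\ \theta\in\omega_P\setminus\omega_P^i}}|\langle h,\phi_P^i\rangle|^2\,|I_P|,
\]
where $K$ runs over all bounded intervals and $\theta$ over $\R$. Passing to the maximal $I_P$ inside $K$, we see that it suffices to take $K$ among the $I_P$, $P\in\bQ$. The size dominates each $|\langle h,\phi_P^i\rangle|$. Let $w_K(x)=(1+(x-x_K)^2/|K|^2)^{-1}$.

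\begin{lemma}\label{l:select}
Assume $\size_i(h,\bQ)\le\sigma$. One can remove from $\bQ$ disjoint trees $\bT$, with each $I_\bT$ among the $I_P$, $P\in\bQ$, so that the remaining set has size at most $\sigma/2$ and
\[
\sigma^2\sum_{I_\bT\subset K}|I_\bT|\lesssim\int|h|^2w_K\le\|h\|_2^2\qquad\text{for every interval }K .
\]
\end{lemma}

\begin{proof}
Write $h_P=\langle h,\phi_P^i\rangle$. It is enough to consider one $\theta$ in each interval of the frequency grid of length $\min_P|\omega_P^i|$. Let $I$ be one of the $I_P$. Consider the tiles not yet removed for which $I_P\subset I$, $\theta\in\omega_P$ and $\theta$ lies to the left of $\omega_P^i$. Call $(I,\theta)$ heavy if the sum of $|h_P|^2|I_P|$ over these tiles exceeds $\sigma^2|I|/8$.

Choose a heavy pair with $\theta$ maximal. Remove the tree $\bT$ of all remaining tiles with $I_P\subset I$ and $\theta\in\omega_P$, and let $\bT'\subset\bT$ consist of the tiles in the sum. Repeat until no heavy pair is left. Then carry out the mirror procedure, with $\theta$ to the right of $\omega_P^i$ and minimal. What remains has size at most $\sigma/2$. By symmetry, we need only count the trees of the first procedure.

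Suppose that $P\in\bT_1'$, $P'\in\bT_2'$ and $\omega_P^i\subsetneq\omega_{P'}^i$. By \eqref{nest}, $\theta_{\bT_1}\in\omega_{P'}^i$. So $\theta_{\bT_1}>\theta_{\bT_2}$, and $\bT_1$ was chosen first. Since $P'$ was not removed with $\bT_1$, we get $I_{P'}\cap I_{\bT_1}=\emptyset$. It follows also that, for fixed $P$, the intervals $I_{P'}$ of all such $P'$ are pairwise disjoint.

Keep only the trees with $I_\bT\subset K$, and let $\Sigma$ be the sum of $|h_P|^2|I_P|$ over the corresponding sets $\bT'$. Put $w(x)=1+\sqrt{-1}\,(x-x_K)/|K|$ and $\psi_P=\overline w\,\phi_P^i$. Multiplication by $\overline w$ does not enlarge the Fourier support, and
\[
|\langle\psi_P,\psi_{P'}\rangle|\lesssim|I_P|^{-1}\big(1+|x_P-x_{P'}|/|I_P|\big)^{-3}\qquad\text{if }|I_{P'}|\le|I_P| .
\]
Since $h_P=\langle h/w,\psi_P\rangle$, we have $\Sigma\le\|h/w\|_2\,\|\sum h_P|I_P|\psi_P\|_2$. Expand the square of the last norm. The pairs with $\omega_P=\omega_{P'}$ contribute $O(\Sigma)$, by Schur's test. By the previous paragraph and the bound $|h_P|\le\sigma$, the other pairs contribute at most a constant times
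\[
\sigma^2\sum_\bT\sum_{P\in\bT'}\int_{\R\setminus I_\bT}\Big(1+\frac{|x-x_P|}{|I_P|}\Big)^{-3}dx\lesssim\sigma^2\sum_\bT|I_\bT|\le8\Sigma .
\]
Here we used that the tiles of $\bT$ with $|I_P|=t$ contribute $O(t)$. Thus $\Sigma\lesssim\|h/w\|_2^2=\int|h|^2w_K$, and the lemma follows.
\end{proof}

We call $\bQ$ a \emph{forest with parameters $(\sigma,n,E)$}, where $n\ge2$ is an integer, if $\size_1(f,\bQ)\le\sigma$, $\size_2(g,\bQ)\le\sigma$, and $\bQ$ is a disjoint union of trees with
\[
\sum_\bT|I_\bT|\le E,\qquad\sum_{I_\bT\subset K}|I_\bT|\le n|K|\quad\text{for every interval }K .
\]
For a tile $P$ in a tree $\bT$, the point $\theta_\bT$ belongs to at most one $\omega_P^i$. Hence every tree $\bT\subset\bQ$ satisfies
\begin{equation}\label{tree}
\sum_{\substack{P\in\bT\\I_P\subset K}}|c_P|^2|I_P|\le2\sigma^4|K|,\qquad
\sum_{\substack{P\in\bT,\ I_P\subset K\\\theta_\bT\in\omega_P^3}}|c_P||I_P|\le\sigma^2|K| .
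\end{equation}

\begin{lemma}\label{l:L2}
If $\bQ$ is such a forest and $\bQ'\subset\bQ$, then
\[
\Big\|\sum_{P\in\bQ'}c_P|I_P|\phi_P^3\Big\|_2\lesssim\sigma^2E^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\|h\|_2=1$. In a tree $\bT\subset\bQ$, apply Cauchy--Schwarz to two factors for which $\theta_\bT\notin\omega_P^i$, and bound the third factor by its size. This gives
\[
\sum_{P\in\bT}|c_P|\,|\langle h,\phi_P^3\rangle|\,|I_P|\le3\sigma^2\size_3(h,\bT)\,|I_\bT| .
\]
Apply Lemma~\ref{l:select} to $h$ and $\bQ'$ successively at the levels $s=2^jE^{-1/2}$, with $j$ decreasing from a large value to $1$. The trees removed at level $s$ have total length $O(s^{-2})$ and contribute $O(\sigma^2/s)$. The remaining set has size at most $E^{-1/2}$. Split along the original trees, it contributes $O(\sigma^2E^{1/2})$.
\end{proof}

Let $H=|f|^2+|g|^2$. For $l\in\Z$ let $\bP^l$ be the set of $P\in\bP$ with
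\[
4^{l-1}<\frac1{|I_P|}\int Hw_{I_P}\le4^l .
\]
If $c>0$ is small, all these $I_P$ lie in $\Omega_l=\{\mathcal MH>c\,4^l\}$. By the maximal theorem,
\begin{equation}\label{Omega}
\sum_l16^l|\Omega_l|\lesssim\|H\|_2^2\lesssim1 .
\end{equation}

\begin{lemma}\label{l:levels}
Apart from tiles with $c_P=0$, the set $\bP^l$ is a disjoint union of forests $\bP^{l,j}$, $j\ge0$, with parameters
\[
\sigma\simeq2^{l-j},\qquad n\simeq4^j,\qquad E\simeq4^j|\Omega_l| .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:select} with $\sigma=\size_1(f,\bP^l)$, assumed positive. At least one tree is removed, and the choice $K=I_\bT$ shows that $\sigma\lesssim2^l$. The same holds for $g$. Now apply the lemma to both $f$ and $g$ at the levels $\sigma=C2^{l-j}$, $j=0,1,\dots$, and let $\bP^{l,j}$ be the set removed at step $j$.

If $K$ is one of the $I_\bT$, the lemma gives $\sum_{I_\bT\subset K}|I_\bT|\lesssim4^j|K|$. Summing this over the maximal $I_\bT$ in a given interval, or in $\Omega_l$, we get the values of $n$ and $E$.
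\end{proof}

\section{The main operator: counting the jumps}\label{s:forest}

This section contains the central estimate. It is stated for functions with compact support, and involves no separation of frequencies.

Fix a dyadic grid $\mathcal G$. A \emph{dyadic forest} consists of finitely many indices $\bT$, each carrying a top $Q_\bT\in\mathcal G$, a real number $\xi_\bT$ and finitely many functions $w_{\bT,Q}$, where $Q\in\mathcal G$ and $Q\subset Q_\bT$. The function $w_{\bT,Q}$ vanishes outside $Q$ and is Lipschitz on $Q$. Put
\[
\beta_{\bT,Q}=\|w_{\bT,Q}\|_\infty+|Q|\operatorname{Lip}(w_{\bT,Q}|_Q).
\]
The forest has parameters $(B,n,E)$, with $n\ge2$ an integer, if for all $K\in\mathcal G$ and all $\bT$
\begin{gather}
\sum_{Q\subset K}\beta_{\bT,Q}^2|Q|\le B^2|K|,\qquad\sum_{Q\subset K}\Big|\int w_{\bT,Q}\Big|\le B|K|,\label{F1}\\
\sum_{Q_\bT\subset K}|Q_\bT|\le n|K|,\qquad\sum_\bT|Q_\bT|\le E.\label{F2}
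\end{gather}
For $k\in\Z$ define
\[
Z_k^\bT=\sum_{|Q|>2^k}w_{\bT,Q},\qquad S_k(x)=\sum_\bT e(\xi_\bT x)Z_k^\bT(x).
\]
Let $\Gamma$ be the largest $L^2$ norm of a sum $\sum e(\xi_\bT x)w_{\bT,Q}(x)$ taken over some set of pairs $(\bT,Q)$.

\begin{proposition}\label{p:forest}
For $1<q<\infty$,
\begin{equation}\label{crude}
J^q(S)\lesssim n^3BE^{1/q}\qquad\text{and}\qquad\Gamma\lesssim n^3BE^{1/2}.
\end{equation}
Moreover,
\begin{equation}\label{fine}
J^2(S)\lesssim(\log n)^4\,\Gamma+n^{-2}BE^{1/2}.
\end{equation}
\end{proposition}

\subsection{Comparison with a martingale}
We fix $\bT$ and drop it from the notation for the functions. Put $\widetilde Z_k=\E_kZ_k$. Both $Z_k$ and $\widetilde Z_k$ vanish outside $Q_\bT$.

\begin{lemma}\label{l:one}
Let $D\ge1$, and suppose that $w_Q=0$ unless $\log_2|Q|$ lies in a fixed residue class modulo $D$. Let $k$ run over this class. Then for $1<q<\infty$
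\begin{gather*}
\Big\|\Big(\sum_k|Z_k-\widetilde Z_k|^2\Big)^{1/2}\Big\|_q\lesssim2^{-D}B\,|Q_\bT|^{1/q},\\
J^q(\widetilde Z)+\Big\|\sum_Qw_Q\Big\|_q\lesssim B\,|Q_\bT|^{1/q}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\beta_k=\sum_{|Q|=2^k}\beta_Q\one_Q$, and let $m_Q$ be the mean of $w_Q$ on $Q$. By \eqref{F1} and the John--Nirenberg inequality, both $(\sum_k\beta_k^2)^{1/2}$ and $\sum_Q|m_Q|\one_Q$ have $L^q$ norm $O(B|Q_\bT|^{1/q})$. The Lipschitz bound gives
\[
|Z_k-\widetilde Z_k|\le\sum_{k'>k}2^{k-k'}\beta_{k'} .
\]
Only $k'\ge k+D$ occur here, and Young's inequality proves the first estimate.

Let $Z^0=\sum_Q(w_Q-m_Q\one_Q)$. Then
\[
\widetilde Z_k=\E_kZ^0+\sum_{|Q|>2^k}m_Q\one_Q .
\]
The last sum has total variation at most $\sum_Q|m_Q|\one_Q$. For every integer $k$ we have $|\E_{k-1}Z^0-\E_kZ^0|\lesssim\sum_{k'\ge k}2^{k-k'}\beta_{k'}$. The dyadic square function estimate thus gives $\|Z^0\|_q\lesssim B|Q_\bT|^{1/q}$. The second estimate follows from this and \eqref{mart}.
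\end{proof}

\subsection{Proof of \eqref{crude}}
Order the indices so that $|Q_\bT|$ is nonincreasing. The rank of $\bT$ is the number of indices up to and including $\bT$ whose top contains $Q_\bT$. Tops of equal rank $i$ are disjoint, and their total length $E_i$ is the measure of $\{\sum\one_{Q_\bT}\ge i\}$. Applying \eqref{F2} to each top of rank $i$, we get $E_{i+2n}\le E_i/2$. Thus $E_i\lesssim2^{-i/(2n)}E$.

Let $S^i$ be the part of $S$ of rank $i$. Lemma~\ref{l:one} with $D=1$, together with \eqref{NV} and the disjointness of the tops, yields
\begin{equation}\label{row}
J^q(S^i)\lesssim2^{-i/(2nq)}BE^{1/q}.
\end{equation}
The same bound holds for the $L^q$ norm of the sum of all terms of rank $i$. Summing by means of \eqref{subJ}, we obtain the first part of \eqref{crude}. The second follows as well, since \eqref{F1} and \eqref{F2} survive the deletion of terms. \qed

\subsection{Proof of \eqref{fine}}
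By \eqref{row} and \eqref{subJ}, the ranks above $R=n^2$ contribute $O(n^{-2}BE^{1/2})$. We delete them, so that each point lies in at most $R$ tops.

Choose $D$ with $n^5\le2^D<2n^5$, and split the terms into $D$ classes according to $\log_2|Q|$ modulo $D$. By \eqref{subJ} this costs a factor $O(D^3)$. It therefore suffices to show, for a single class, that
\begin{equation}\label{goal}
\lambda^2\int N_\lambda(S)\lesssim D^2\Gamma^2+R^24^{-D}B^2E .
\end{equation}
The index $k$ will run over the elements of this class in an interval $[k_-,k_+]$. We take the endpoints in the class, with $2^{k_-}<|Q|\le2^{k_+}$ for all $Q$ that occur.

Put $\widetilde S_k=\sum_\bT e(\xi_\bT x)\widetilde Z_k^\bT$ and $\varepsilon_k=S_k-\widetilde S_k$. Cauchy--Schwarz and Lemma~\ref{l:one} give
\begin{equation}\label{eps}
\int\sum_k|\varepsilon_k|^2\lesssim R\,4^{-D}B^2E .
\end{equation}

Let $\lambda'=\lambda/(8R)$. At each point we define stopping scales, starting with $\tau_0=k_+$. Let $\tau_{i+1}$ be the largest $k<\tau_i$ such that
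\[
|\widetilde Z_k^\bT-\widetilde Z_{\tau_i}^\bT|>\lambda'\quad\text{for some }\bT,
\]
and let $\tau_{i+1}=k_-$ if there is no such $k$. Denote by $\nu$ the number of steps at which such a $k$ exists, so that $\tau_i=k_-$ for $i>\nu$. Then $\nu\le\sum_\bT N_{\lambda'}(\widetilde Z^\bT)$, and Lemma~\ref{l:one} implies
\begin{equation}\label{nu}
\lambda^2\int\nu\lesssim R^2B^2E .
\end{equation}

Put $Y_i=S_{\tau_i}$. For $k>k_-$ define $i(k)$ by $\tau_{i(k)+1}<k\le\tau_{i(k)}$, and let $i(k_-)=\nu+1$. Then
\[
S_k=Y_{i(k)}+\big(\widetilde S_k-\widetilde S_{\tau_{i(k)}}\big)+\varepsilon_k-\varepsilon_{\tau_{i(k)}} .
\]
The term in parentheses has modulus at most $R\lambda'=\lambda/8$, so it has no jump larger than $\lambda/4$. Since $i(k)$ is monotone, \eqref{sub} and \eqref{NV} give
\begin{equation}\label{SY}
N_\lambda(S)\le N_{\lambda/4}\big((Y_i)_{i=0}^{\nu+1}\big)+C\lambda^{-2}\sum_k|\varepsilon_k|^2 .
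\end{equation}

Divide the indices $i$ into the packs $[m4^D,(m+1)4^D]$, $m\ge0$. A jump of $(Y_i)_{i=0}^{\nu+1}$ that is not contained in one pack passes over a point $m4^D$ with $1\le m\le4^{-D}\nu$. Among nonoverlapping jumps, at most $4^{-D}\nu$ are of this kind. For the others we use \eqref{NV} and \eqref{RM} in each pack. After Cauchy--Schwarz in $d$, the result is
\begin{equation}\label{packs}
\lambda^2N_{\lambda/4}\big((Y_i)_{i=0}^{\nu+1}\big)\lesssim4^{-D}\lambda^2\nu+D\sum_{d=0}^{2D}\sum_{i\ge0}|Y_{(i+1)2^d}-Y_{i2^d}|^2 .
\end{equation}

The function $\widetilde Z_k^\bT$ is constant on the intervals of $\mathcal G$ of length $2^k$. So each set $\{\tau_i\ge k\}$ is a union of such intervals. If $|Q|=2^k$ and $i<i'$, the condition $\tau_{i'}<k\le\tau_i$ thus holds either on all of $Q$ or nowhere on $Q$. This means that $Y_{i'}-Y_i$ is the sum of $e(\xi_\bT x)w_{\bT,Q}$ over a set of pairs $(\bT,Q)$ which does not depend on $x$. Nonoverlapping intervals $[i,i']$ give disjoint sets of pairs. Averaging over independent signs, we conclude that for each $d$
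\[
\sum_i\|Y_{(i+1)2^d}-Y_{i2^d}\|_2^2=\operatorname*{Avg}_{\pm}\Big\|\sum_i\pm\big(Y_{(i+1)2^d}-Y_{i2^d}\big)\Big\|_2^2\le4\Gamma^2 .
\]
Together with \eqref{eps}--\eqref{packs}, this proves \eqref{goal}, and with it Proposition~\ref{p:forest}. \qed

\section{The main operator: conclusion}\label{s:main}

\subsection{A single forest}
We freeze the frequency in each tree and cut off the tails of the wave packets.

\begin{proposition}\label{p:level}
Let $\bQ$ be a forest with parameters $(\sigma,n,E)$. Then for $1<q<\infty$
\[
J^q(S^\bQ)\lesssim n^3\sigma^2E^{1/q},\qquad J^2(S^\bQ)\lesssim(\log n)^4\sigma^2E^{1/2}.
\]
\end{proposition}

\begin{proof}
For $P$ in the tree $\bT$, put $\xi_\bT=\nu_3\theta_\bT$ and $u_P(x)=e(-\xi_\bT x)|I_P|\phi_P^3(x)$. Since $\theta_\bT\in\omega_P$,
\[
|u_P|+|I_P||u_P'|\lesssim\big(1+|x-x_P|/|I_P|\big)^{-30}.
\]
Further, $\int u_P=0$ unless $\theta_\bT\in\omega_P^3$.

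Let $\chi\ge0$ be smooth, supported in $(-\frac12,\frac12)$ and equal to $1$ near $0$. For $m\ge0$ let $\chi_{P,m}(x)=\chi((x-x_P)/(2^m|I_P|))$ and
\[
u_{P,m}=u_P\chi_{P,m}+\frac{\chi_{P,m}}{\int\chi_{P,m}}\int u_P(1-\chi_{P,m}).
\]
Then $\int u_{P,m}=\int u_P$, and $u_{P,m}\to u_P$ uniformly. Each of the families $v_P=u_{P,m}$ and $v_P=2^{20m}(u_{P,m}-u_{P,m-1})$ satisfies
\begin{equation}\label{vP}
\operatorname{supp}v_P\subset2^mI_P,\qquad|v_P|+|I_P||v_P'|\lesssim1,
\end{equation}
and $\int v_P=0$ unless $\theta_\bT\in\omega_P^3$.

We claim that, for such $v_P$, the terms $c_Pe(\xi_\bT x)v_P(x)$ can be arranged in two dyadic forests with parameters
\begin{equation}\label{param}
\big(C4^m\sigma^2,\ C2^mn,\ C2^mE\big).
\end{equation}
Use the standard dyadic grid and the grid of intervals $2^k([j,j+1)+(-1)^k/3)$. At the scale $2^k$, their endpoints are at distance at least $2^k/3$ from each other. So $2^mI_P$ is contained in an interval $Q_P$ of length $2^{m+2}|I_P|$ from one of the grids. We sort the tiles according to that grid.

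For $P\in\bT$, the ancestor of $Q_P$ of length $2^{m+2}|I_\bT|$ meets $I_\bT$, so it has at most two possible positions. We split $\bT$ accordingly and take these ancestors as tops. If such a top lies in $K$, then $I_\bT\subset3K$. This gives \eqref{F2}.

Let $w_{\bT,Q}$ be the sum of $c_Pv_P$ over the tiles of $\bT$ with $Q_P=Q$. There are $O(2^m)$ of them, so
\[
\beta_{\bT,Q}^2|Q|\lesssim2^{4m}\sum_{Q_P=Q}|c_P|^2|I_P|,\qquad
\Big|\int w_{\bT,Q}\Big|\lesssim2^m\sum_{Q_P=Q,\ \theta_\bT\in\omega_P^3}|c_P||I_P| .
\]
Now \eqref{tree} gives \eqref{F1}, and the claim is proved. Since $|Q_P|/|I_P|$ is constant, truncation in $|Q_P|$ is the same as truncation in $|I_P|$.

Write $u_P=u_{P,m_0}+\sum_{m>m_0}(u_{P,m}-u_{P,m-1})$. By \eqref{crude} and \eqref{param}, the family corresponding to the $m$th difference satisfies
\begin{equation}\label{tail}
J^q\lesssim2^{-14m}n^3\sigma^2E^{1/q}.
\end{equation}
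With $q=2$, the same quantity bounds the $L^2$ norm of the sum of these differences over any subset of $\bQ$. To see this, apply the claim to that subset. Taking $m_0=0$ and using \eqref{crude} also for $u_{P,0}$, we get the first estimate of the proposition from \eqref{subJ}.

For the second, take $2^{m_0}\simeq n$. By \eqref{tail}, the terms with $m>m_0$ contribute $O(\sigma^2E^{1/2})$ to $J^2$, and also to the $L^2$ norm of the sum over any subset of $\bQ$. In view of Lemma~\ref{l:L2}, the two dyadic forests formed with $u_{P,m_0}$ therefore have $\Gamma\lesssim\sigma^2E^{1/2}$. Their parameters are comparable to $(n^2\sigma^2,n^2,nE)$. So \eqref{fine} bounds their contribution by a constant times
\[
(\log n)^4\sigma^2E^{1/2}+n^{-4}\cdot n^2\sigma^2(nE)^{1/2},
\]
as required.
\end{proof}

\subsection{Proof of Proposition \ref{p:model}}
For the forests $\bP^{l,j}$ of Lemma~\ref{l:levels}, with $n\simeq4^j$, Proposition~\ref{p:level} gives
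\[
J^2\lesssim n^{-1/2}(\log n)^4\,4^l|\Omega_l|^{1/2},\qquad J^q\lesssim n^3\,4^l|\Omega_l|^{1/q}.
\]
For each fixed $\lambda$ we combine these by H\"older's inequality, giving weight $9/10$ to the first and weight $1/10$ to the second, with $q=3/2$ or $q=4$. We obtain two exponents $1<q_-<2<q_+$ such that
\[
J^{q_\pm}(S^{\bP^{l,j}})\lesssim4^{-j/10}\,4^l|\Omega_l|^{1/q_\pm}.
\]
Summing in $j$ by \eqref{subJ}, we get
\begin{equation}\label{Pl}
J^{q_\pm}(S^{\bP^l})\lesssim4^l|\Omega_l|^{1/q_\pm}.
\end{equation}

Fix $\lambda>0$ and $l_0\in\Z$, and let $\lambda_l=\lambda/(4(1+|l-l_0|)^2)$. By \eqref{sub},
\[
\lambda N_\lambda(S^\bP)^{1/2}\le4\sum_l(1+|l-l_0|)^2\,\lambda_lN_{\lambda_l}(S^{\bP^l})^{1/2}.
\]
Use \eqref{Pl} with $q_+$ for $l\le l_0$ and with $q_-$ for $l>l_0$. With $y_l=16^l|\Omega_l|$, Chebyshev's inequality yields
\begin{multline*}
16^{l_0}\big|\{\lambda N_\lambda(S^\bP)^{1/2}>4^{l_0}\}\big|\\
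\lesssim\sum_{q\in\{q_-,q_+\}}\Big(\sum_l(1+|l-l_0|)^2\,4^{-|l-l_0|\,|1-2/q|}\,y_l^{1/q}\Big)^q .
\end{multline*}
Sum over $l_0$. Young's inequality and \eqref{Omega} give
\[
\|\lambda N_\lambda(S^\bP)^{1/2}\|_2^2\lesssim\sum_ly_l\lesssim1 .
\]
This proves Proposition~\ref{p:model}, and hence Theorems~\ref{thm:R} and~\ref{thm}. \qed

\section{Variation and sharpness}\label{s:var}

\begin{proof}[Proof of Corollary \ref{cor}]
We adapt Bourgain's passage from jumps to variation \cite{Bo89}. Assume $2<\varrho\le3$ and $\|f\|_4=\|g\|_4=1$. Let $\mathcal M_ah=\sup_NN^{-1}\sum_{n=1}^N|h|\circ T^{an}$, and put
\[
G=(\mathcal M_a|f|^3)^{1/3}+(\mathcal M_b|g|^3)^{1/3},\qquad X_i=\{2^{i-1}<G\le2^i\}.
\]
The maximal ergodic theorem gives $\sum_i16^i\mu(X_i)\lesssim1$. The averages vanish where $G=0$, and $|\mathcal A_N(f,g)|\le4^i$ on $X_i$. Let $\lambda_{i,d}=2^{-d}4^i$. Sorting the increments by size and using $u^2\le1+u^\varrho$, we get on $X_i$
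\begin{equation}\label{VN}
\|\mathcal A_N(f,g)\|_{v(\varrho)}^2\le16^i+8\sum_{d\ge0}2^{-d(\varrho-2)}\lambda_{i,d}^2\,N_{\lambda_{i,d}}\big(\mathcal A_N(f,g)\big).
\end{equation}

With $\epsilon=2^{-d-3}$, let $f_{i,d}$ be the restriction of $f$ to $\{\epsilon^22^i<|f|\le\epsilon^{-2}2^i\}$, and define $g_{i,d}$ in the same way. Then $|f-f_{i,d}|^2\le\epsilon^44^i+\epsilon^22^{-i}|f|^3$. Hence $\mathcal M_a|f-f_{i,d}|^2\le2\epsilon^24^i$ on $X_i$, and similarly for $g$. By Cauchy--Schwarz,
\[
|\mathcal A_N(f,g)-\mathcal A_N(f_{i,d},g_{i,d})|\le3\epsilon4^i=\tfrac38\lambda_{i,d}\qquad\text{on }X_i .
\]
So on $X_i$ every jump of $\mathcal A_N(f,g)$ larger than $\lambda_{i,d}$ is a jump of $\mathcal A_N(f_{i,d},g_{i,d})$ larger than $\lambda_{i,d}/4$. Theorem~\ref{thm} now implies
\[
\sum_i\int_{X_i}\lambda_{i,d}^2N_{\lambda_{i,d}}\big(\mathcal A_N(f,g)\big)\,d\mu\lesssim\sum_i\big(\|f_{i,d}\|_4^4+\|g_{i,d}\|_4^4\big)\lesssim d+1 .
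\]
Inserting this in \eqref{VN}, we bound the square of the $L^2$ norm by $C(\varrho-2)^{-2}$.
\end{proof}

Finally we recall why the order $2$ cannot be improved. The obstruction is already present for $g=1$. Let $T$ be translation by $(\alpha_1,\dots,\alpha_K)$ on the torus $(\R/\Z)^K$, and let $f(x)=\sum_ke(x_k)$. Then $\|f\|_4\simeq K^{1/2}$ and
\[
\mathcal A_N(f,1)(x)=\sum_km_N(\alpha_k)\,e(x_k),\qquad m_N(\alpha)=\frac1N\sum_{n=1}^Ne(an\alpha).
\]
Start with $N_0=1$. Given $N_{k-1}$, choose $\alpha_k\ne0$ so small that $|m_N(\alpha_k)-1|<(10K)^{-2}$ for $N\le N_{k-1}$. Then choose $N_k>N_{k-1}$ so that $|m_N(\alpha_k)|<(10K)^{-2}$ for $N\ge N_k$. Along the sequence $N_0,\dots,N_K$, the averages are within $1/(100K)$ of the random walk $\sum_{k'>k}e(x_{k'})$.

There are thus $K$ jumps larger than $1/2$ at every point. An estimate with $N_\lambda^{1/\varrho}$ in place of $N_\lambda^{1/2}$ would give $K^{1/\varrho}\lesssim K^{1/2}$, which forces $\varrho\ge2$. By a theorem of Qian \cite{Qian}, the $2$-variation of the walk exceeds $c(K\log\log K)^{1/2}$ with probability tending to $1$. So the $2$-variation admits no bound of the form in Corollary~\ref{cor} with a constant independent of the system.

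\end{document}
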